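\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{note}[thm]{Notation}
\newtheorem{para}[thm]{}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Ann}{Ann}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\mb}[1]{\mathbb{#1}}
\title{The Griffiths-Harris Conjecture on Picard Numbers in Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $U_d$ be the space of smooth complex surfaces of degree $d$ in $\mb{P}^3$. For $d\ge4$, the Noether-Lefschetz theorem says that the surfaces with Picard number greater than one form a countable union of proper subvarieties, the \emph{Noether-Lefschetz locus}. Its components have codimension between $d-3$ and $\binom{d-1}{3}$, and those of the largest codimension are dense \cite{CHM}. At the other end, for $d\ge5$, Green \cite{G1} and Voisin \cite{V1} identified the largest component with the surfaces containing a line, and Voisin \cite{V2} identified the next one with the surfaces containing a conic. Otwinowska \cite{Ot} showed that, for $d$ large with respect to $b$, curves of degree at most $b$ account for all components of codimension at most $bd$.

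Write $\NL_{r,d}\subset U_d$ for the locus where the Picard number is at least $r$. A conjecture of Griffiths and Harris \cite{GH}, recalled in \cite[\S5]{Dan}, predicts that for $3\le r\le d$ no component of $\NL_{r,d}$ is larger than the family of surfaces containing $r-1$ coplanar lines. Dan \cite{Dan} proved this for fixed $r$ and $d\gg r$. His proof uses Otwinowska's theorem, which requires $d\ge C(r-1)^8$. In this article we prove the whole conjecture (see Theorem \ref{main}).

\begin{thm}\label{intro1}
Let $3\le r\le d$. Every irreducible component $L$ of $\NL_{r,d}$ satisfies
\[\codim L\ge (r-1)(d-3)-\binom{r-3}{2}.\]
The surfaces containing $r-1$ coplanar lines form a component of exactly this codimension. If $d\ge8$ and $5\le r<d$, it is the only one.
\end{thm}

For $r=d$ the bound is $\binom d2-3$, so we have to understand Hodge loci whose codimension is quadratic in $d$. They may be non-reduced, and no lower bound on $d$ is at our disposal. The main step is the following (see Theorem \ref{support}).

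\begin{thm}\label{intro2}
Let $d\ge7$, and let $L\subset U_d$ be an irreducible $\mathrm{GL}_4$-invariant closed subvariety of codimension less than $\binom d2-3$. For very general $X\in L$, the space $\NS(X)_{\mb{Q}}$ is spanned by curves which lie on surfaces of degree at most $d/2$.
\end{thm}

To prove it we find a form of low degree annihilating a given Hodge class, and differentiate this relation to all orders along $L$. This produces a linear system of surfaces on which the class stays algebraic. A monodromy theorem of Di Gennaro and Franco \cite{DF}, which extends work of Otwinowska and Saito \cite{OS}, then places the class on the base curve. The idea of differentiating such relations goes back to Voisin \cite{V3}; see also \cite{Ot,Mac}. Once the curves are found we count parameters in the Hilbert scheme, as in \cite{Dan}. Our curves can have degree much larger than $d$, so we control them through their plane sections, in the manner of Gruson and Peskine \cite{GP}. The degrees $5$ and $6$, and most of degree $7$, are settled by an argument with Lefschetz pencils.

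For $d\ge6$ we use the Eisenbud-Green-Harris conjecture, which was proved in characteristic zero in the recent preprint \cite{OAI}. The case we need is stated as Theorem \ref{egh}.

\section{Periods along the Noether-Lefschetz locus}

\begin{para}
This section sets up the period functionals of a Hodge class and derives a first estimate from them. For residues and Hodge loci we refer to \cite[\S5, 6]{V4}.
\end{para}

\begin{note}\label{setup}
Put $S=\mb{C}[x,y,z,w]$ and regard $U_d$ as an open subset of $S_d$. We write $X_F$ for the surface $F=0$, $H_X$ for the hyperplane class, and $a_+=\max(a,0)$. Set
\[\N(k)=\sum_{i=1}^k(d-i)-3,\qquad B=\N(d-1)=\binom d2-3.\]
The bound in Theorem \ref{intro1} is $\N(r-1)$.

Let $d\ge4$, and fix an irreducible $\mathrm{GL}_4$-invariant closed subvariety $L\subset U_d$ of codimension $c$. Components of $\NL_{r,d}$ are of this kind. Choose a countable algebraically closed field $K\subset\mb{C}$ over which $L$ is defined. A point of $L$ is \emph{very general} if it lies in no proper subvariety defined over $K$. Any two such points are conjugate under $\mathrm{Aut}(\mb{C}/K)$.

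Let $L^\circ$ be a small ball in the smooth locus of $L$, which we shrink when necessary. Let $\Lambda$ be the space of flat primitive rational classes which are of type $(1,1)$ on all of $L^\circ$. Then $\NS(X_F)_{\mb{Q}}=\mb{Q}H_X\oplus\Lambda$ for almost every $F\in L^\circ$.
\end{note}

\begin{para}
The ring $S$ acts on $\bigoplus_t S_t^*$ by $(G\chi)(Q)=\chi(GQ)$. For $F\in L^\circ$ let $T=T_FL\subset S_d$. By invariance, $T$ contains the products of linear forms with the partial derivatives of $F$. Let $h$ be the Hilbert function of $S/(T,F_x,F_y,F_z,F_w)$. We may assume that it is independent of $F$. For $t\ge d$ put
\[E_t=\{\chi\in S_t^* : T\chi=0\}.\]
Then $\dim E_t=h(t)$ and $h(d)=c$, and the partial derivatives of $F$ annihilate $E_t$.
\end{para}

\begin{para}
Let $\Omega$ be the standard generator of $H^0(\Omega^3_{\mb{P}^3}(4))$. For $\gamma\in\Lambda_{\mb{C}}$ and $n\ge0$, define $\mu_n=\mu_n^\gamma\in S^*_{(n+1)d-4}$ by
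\[\mu_n(Q)=n!\int_{\mathrm{Tube}(\gamma)}\frac{Q\,\Omega}{F^{n+1}}.\]
Write $\partial_G$ for the derivative with respect to $F$ in the direction $G\in S_d$. Differentiation under the integral and reduction of the pole order give
\begin{equation}\label{rules}
\partial_G\mu_n=-G\mu_{n+1},\qquad F\mu_{n+1}=(n+1)\mu_n,\qquad \mu_{n+1}(F_xQ)=\mu_n(Q_x),
\end{equation}
and likewise for $y,z,w$. Since $\gamma$ has type $(1,1)$, we have $\mu_0=0$ on $L^\circ$. Hence $\mu_1\in E_{2d-4}$. The residues of forms with a double pole span $F^1H^2_{\mathrm{prim}}$, so $\gamma\mapsto\mu_1^\gamma$ is injective.
\end{para}

\begin{prop}\label{pencil}
Let $d\ge5$ and $c<B$. If $k\le d-1$ and $\dim\Lambda\ge k$, then $h(2d-5)\ge2k$.
\end{prop}

\begin{proof}
Suppose not, and fix a subspace $V\subset\Lambda_{\mb{C}}$ of dimension $k$. For every $F$ and every coordinate system, the map
\[\phi:V^2\to E_{2d-5},\qquad(\gamma,\gamma')\mapsto x\mu_1^\gamma+y\mu_1^{\gamma'}\]
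has a kernel. Take $F$ and the coordinates general, so that $\phi$ has locally constant rank. For $0\ne(\gamma,\gamma')\in\ker\phi$ put $\nu=x\mu_2^\gamma+y\mu_2^{\gamma'}\in S^*_{3d-5}$. By \eqref{rules},
\[F\nu=F_z\nu=F_w\nu=0,\qquad F_x\nu=\mu_1^\gamma,\qquad F_y\nu=\mu_1^{\gamma'}.\]
In particular $\nu\ne0$. Extend $(\gamma,\gamma')$ to a local section of $\ker\phi$ on $L^\circ$ and differentiate. This gives $T\nu\subset\mathrm{im}\,\phi$, so
\begin{equation}\label{upper}
\dim S_d\nu\le c+2k-1.
\end{equation}

By Bertini's theorem, $Z=\{F=F_z=F_w=0\}$ is a reduced finite complete intersection. Its Hilbert function satisfies $h_Z(i)+h_Z(3d-6-i)=|Z|$. Thus $\nu=\sum_{p\in Z}a_p\,\mathrm{ev}_p$ for unique scalars $a_p$. The pairs consisting of a coordinate system and a point of $Z$ form an irreducible variety, since they are fibred over $X_F$ with irreducible fibres. So if one coefficient $a_p$ vanished on all of $\ker\phi$, then every coefficient would. Hence a general element of $\ker\phi$ has $a_p\ne0$ for all $p$.

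Now $\dim S_d\nu$ is the rank of the pairing $\sum a_pG(p)Q(p)$ on $S_d\times S_{2d-5}$. By Sylvester's inequality it is at least
\[h_Z(d)+h_Z(2d-5)-|Z|=h_Z(d)-h_Z(d-1)=\binom{d+2}{2}-7.\]
With \eqref{upper} and $k\le d-1$ this gives $c\ge B$, a contradiction.
\end{proof}

\begin{para}\label{macaulay}
We recall three consequences of the theorems of Macaulay, Gotzmann and Green \cite{G2}. Let $A=S/I$ have Hilbert function $a$.
\begin{enumerate}[(i)]
\item If $u\le t$, then $a(u)\ge\min(u+1,a(t))$.
\item If $0<a(t)\le t$ and $I_t$ has no base point, then $a(t+1)<a(t)$.
\item If $x$ is a general linear form and $\dim(A/xA)_t\ge m$ with $m\le t$, then $a(t)\ge\sum_{i=0}^{m-1}(t+1-i)$.
\end{enumerate}
For the next statement, list the monomials of a given degree having all exponents at most $d-2$ by increasing exponent of $w$, then of $z$, then of $y$.
\end{para}

\begin{thm}[{\cite{OAI}}]\label{egh}
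Let $I\subset S$ be a homogeneous ideal containing a regular sequence of four forms of degree $d-1$. There is a set of monomials, closed under taking divisors, which in each degree $t$ consists of the first $\dim(S/I)_t$ monomials of this list.
\end{thm}

\noindent We call these the \emph{standard monomials} of $I$. They are the monomials outside the lex-plus-powers ideal with the Hilbert function of $I$.

\section{Hodge locus and surfaces of low degree}

\begin{para}
The aim of this section is Theorem \ref{intro2}. We first show that the vanishing of certain periods forces a class to be supported on a given surface. We then construct such a surface.
\end{para}

\subsection{A criterion for the support of a class}

\begin{thm}[{\cite[\S3]{DF}}]\label{df}
Let $W$ be an integral non-degenerate projective threefold with isolated singularities, and let $X$ be a general hyperplane section. Then $H^2(X,\mb{Q})=I\oplus V$, where $I$ is the space of monodromy invariants and $V$ is zero or an irreducible representation of the monodromy group. The space $I$ is the image of the second cohomology of a resolution of $W$.
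\end{thm}

\begin{prop}\label{criterion}
Let $F\in L^\circ$, $\gamma\in\Lambda$ and $0\ne Q\in S_q$ with $0<q<d$. If $Q^n\mu_n^\gamma=0$ at $F$ for all $n\ge0$, then $\gamma$ is a rational combination of the components of $X_F\cap\{Q=0\}$.
\end{prop}

\begin{proof}
For small $A\in S_{d-q}$, the value of $\mu_0$ at $F+AQ$ is $\sum_n(-A)^nQ^n\mu_n/n!=0$. So $\gamma$ stays of type $(1,1)$ on the surfaces $X_{F+AQ}$. These are the hyperplane sections $t=A$ of the integral threefold
\[W=\{F+tQ=0\}\subset\mb{P}(1,1,1,1,d-q),\]
embedded by $\mo(d-q)$. As $X_F$ is smooth, $W$ has isolated singularities, and Theorem \ref{df} applies.

The open subset $Q\ne0$ of $W$ is isomorphic to $\mb{P}^3\setminus\{Q=0\}$, which is rational and has finite class group. So the second cohomology of a resolution of $W$ is spanned by divisors lying over $Q=0$. Therefore $I$ is spanned by the components of $X_F\cap\{Q=0\}$.

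By analytic continuation, the rational classes which stay of type $(1,1)$ for all small $A$ form a subrepresentation. It contains $I$ and $\gamma$, and it is proper because $h^{2,0}(X_F)>0$. Hence it equals $I$.
\end{proof}

\subsection{Construction of the surface}

\begin{note}
Assume $d\ge7$ and $c<B$, and put $e=\lfloor(d-1)/2\rfloor$. In the next two lemmas, $\sigma\in\{2d-4,2d-3\}$ and $0\ne\chi\in E_\sigma$. Set
\[b_{2d-4}=\binom{d-2}{2}-\binom{e+1}{2},\qquad b_{2d-3}=\binom{d-1}{2}-\binom e2.\]
The first lemma follows the method of Migliore, Nagel and Zanello \cite{MNZ}.
\end{note}

\begin{lem}\label{growth}
The Hilbert function $a$ of $A=S/\Ann\chi$ satisfies $a(e)\le a(d)-(d-4-e)$.
\end{lem}

\begin{proof}
The algebra $A$ is Gorenstein with socle degree $\sigma$, so $a(d)=a(\sigma-d)$. It is enough to prove $a(u-1)<a(u)$ for $1\le u\le\sigma-d$. Let $x$ be a general linear form, let $q$ be the Hilbert function of $A/xA$, and put $t=\sigma+1-u\ge d+1$. By duality,
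\[a(u)-a(u-1)=q(u)-q(t).\]
Since $a(d)\le c<\binom{d+2}{2}-6$, we have $q(d)\le d-3$ by \ref{macaulay}(iii).

If $q(t)>0$, then \ref{macaulay}(ii) gives $q(t)<q(t-1)$ and $q(t)\le 2d-3-t\le u$. So $q(u)>q(t)$ by \ref{macaulay}(i).

If $q(t)=0$, we must exclude $q(u)=0$. In that case $x:A_{i-1}\to A_i$ is bijective for $u\le i\le t$. Then $x^{-1}y,x^{-1}z,x^{-1}w$ are commuting endomorphisms of $A_{d-1}\ne0$. A common eigenvector of their transposes, viewed in $S_{d-1}^*$, is evaluation at a point. All partial derivatives of $F$ vanish at that point, which is impossible.
\end{proof}

\begin{lem}\label{hall}
If $W\subset S_e\chi$ is a subspace with $\dim S_{d-e}W\le b_\sigma$, then $\dim W\le\dim S_{d-e}W$.
\end{lem}

\begin{proof}
The ideal $\Ann W$ contains the partial derivatives of $F$. It has $\dim W$ standard monomials of degree $\sigma-e$, and $\dim S_{d-e}W$ of degree $\sigma-d$. Put $p=2\sigma-3d-e+5$, so that $1\le p\le\sigma-d$. The monomial $M=x^{d-2}y^{d-2}z^{p-1}$ has exactly $b_\sigma$ divisors of degree $\sigma-d$, and they come first in the list. By Theorem \ref{egh}, every standard monomial of degree at least $\sigma-d$ divides $M$.

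Now $\deg M=(\sigma-e)+(\sigma-d)$. The divisors of $M$ can be partitioned into symmetric chains \cite{BTK}. So there is a bijection from those of degree $\sigma-e$ to those of degree $\sigma-d$ which sends each monomial to one of its divisors. It takes standard monomials to standard monomials.
\end{proof}

\begin{lem}\label{ann}
Suppose $d\notin\{8,10,12\}$ and $0\ne\gamma\in\Lambda$. For each $F\in L^\circ$, some non-zero $P\in S_e$ annihilates $\mu_1^\gamma$ and all the spaces $E_t$ with $t\ge2d-3$.
\end{lem}

\begin{proof}
Since $S_{t-2d+3}E_t\subset E_{2d-3}$, it suffices to treat $t=2d-3$. Let $\chi_0,\dots,\chi_m$ consist of $\mu_1^\gamma$ and a basis of $E_{2d-3}$. If some basis element $\chi$ has $\dim S_d\chi>b_{2d-3}$, take it as $\chi_0$. Otherwise take $\chi_0=\mu_1^\gamma$. Put $I_i=\bigcap_{j\le i}\Ann\chi_j$ and, for $i\ge1$, $W_i=(I_{i-1})_e\chi_i$. Then
\[\dim W_i=\dim(I_{i-1}/I_i)_e,\qquad \dim S_{d-e}W_i\le\dim(I_{i-1}/I_i)_d,\qquad \dim(S/I_m)_d\le c.\]

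We have $b_{2d-4}+b_{2d-3}=(d-2)^2-e^2\ge B-2$, because $(d-5)(d-7)\ge0$. With the first choice of $\chi_0$, therefore,
\[\dim S_{d-e}W_i\le c-b_{2d-3}-1\le b_{2d-4}\le b_{2d-3}.\]
With the second choice, $\chi_i\in E_{2d-3}$ and $\dim S_{d-e}W_i\le b_{2d-3}$. So Lemma \ref{hall} applies to every $W_i$. Adding its conclusions to that of Lemma \ref{growth} for $\chi_0$, we get
\[\dim(S/I_m)_e\le c-(d-4-e)\le\binom d2-d+e.\]
For odd $d$ the right side is $2e^2-1$, which is less than $\binom{e+3}{3}$. For even $d$ it is $2e^2+2e-1$, which is less than $\binom{e+3}{3}$ since $e\ge6$. Hence $(I_m)_e\ne0$.
\end{proof}

\begin{thm}\label{support}
Let $d\ge7$ and $c<B$. For very general $F\in L$, the space $\NS(X_F)_{\mb{Q}}$ is spanned by integral curves lying on surfaces of degree at most $d/2$.
\end{thm}

\begin{proof}
It suffices to prove this for one very general point. Let $\gamma$ run through a basis of $\Lambda$. We show that, after shrinking $L^\circ$, Proposition \ref{criterion} applies at almost every $F$ with $Q$ a power of a form of degree at most $d/2$.

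The basic observation is the following. Suppose that a form $P$ depends holomorphically on $F\in L^\circ$ and that $P^a\mu_n=0$ identically. Differentiate in a direction $G\in T$ and multiply by $P$. By \eqref{rules} the result is $GP^{a+1}\mu_{n+1}=0$. Thus
\begin{equation}\label{step}
P^a\mu_n\equiv0\quad\Longrightarrow\quad T\cdot P^{a+1}\mu_{n+1}=0.
\end{equation}

Suppose first that $d\notin\{8,10,12\}$. After shrinking $L^\circ$, the form $P$ of Lemma \ref{ann} can be chosen holomorphically. We claim that $P^{2n-1}\mu_n=0$ for all $n\ge1$. This holds for $n=1$. If it holds for $n$, then \eqref{step} puts $P^{2n}\mu_{n+1}$ in $E_t$ with $t=2d-4+n(d-2e)\ge2d-3$, and $P$ annihilates this space. This proves the claim. Since $2e<d$, we can take $Q=P^2$.

Now let $d\in\{8,10,12\}$, and put $q=d/2$ and $t_n=d-4+nq$. Consider the analytic sets
\[Z_n=\{(F,[P])\in L^\circ\times\mb{P}(S_q): P^j\mu_j=0\text{ for }0\le j\le n\}.\]
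Decompose each of them into countably many complex manifolds. By Sard's theorem, for almost every $F$, a local holomorphic section of $Z_n\to L^\circ$ passes through every point of the fibre $Z_n(F)$, for every $n$. By \eqref{step}, $P^{n}\mu_{n}\in E_{t_n}$ for all $[P]\in Z_{n-1}(F)$. So $Z_n(F)$ is cut out of $Z_{n-1}(F)$ by $h(t_n)$ homogeneous equations. As $Z_0(F)=\mb{P}(S_q)$, the sets $Z_n(F)$ have a common point provided that $\sum_{n\ge1}h(t_n)<\dim S_q$.

Since $h(d)\le B-1$, Theorem \ref{egh} shows that the standard monomials of degree at least $d$ are among the $x^iy^jz^l$ with $i,j\le d-2$ listed below.
\[\begin{array}{c|c|l|c|c|c}
d&B-1&\text{condition}&t_1,t_2&\text{bounds for }h(t_1),h(t_2)&\dim S_q\\ \hline
8&24&l\le3&8,12&24,\ 10&35\\
10&41&l\le4,\text{ or }l=5,\ j\le1&11,16&40,\ 15&56\\
12&62&l\le5,\text{ or }l=6,\ j\le4&14,20&60,\ 22&84
\end{array}\]
In each case $h(t_n)=0$ for $n\ge3$. So a common point $[P]$ exists, and we take $Q=P$.
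\end{proof}

\section{Variation of curves}

\begin{para}
We now bound $c$ by counting the parameters of the curves given by Theorem \ref{support}. Throughout this section $F\in L$ is very general and $X=X_F$. All curves are reduced and lie on $X$, so they are local complete intersections.
\end{para}

\subsection{Plane sections and parameter counts}

\begin{note}
Let $C$ be a curve of degree $n$ with Hilbert function $h_C$. Let $\mathcal{H}_C$ be the smallest subvariety of the Hilbert scheme which is defined over $K$ and contains $C$. Put
\[\delta(C)=\dim\mathcal{H}_C,\qquad v_t(C)=h_C(t)-\delta(C).\]
Thus $\delta(C)$ is the transcendence degree over $K$ of the field of definition of $C$, and $\dim L$ is that of $F$. Since $F\in(I_C)_d$, we have
\begin{equation}\label{count}
c\ge v_d(C).
\end{equation}
The number $\delta$ is subadditive on unions. If a surface of degree $t$ contains $C'$ and no component of $C''$, multiplication by its equation therefore gives
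\begin{equation}\label{horace}
v_d(C'\cup C'')\ge v_d(C')+v_{d-t}(C'').
\end{equation}
Let $\Gamma$ be a general plane section of $C$, with Hilbert function $H$. Put
\[g(i)=H(i)-H(i-1),\qquad D=\sum_{i\ge0}(n-H(i))=\sum_i i\,g(i).\]
We have $h_C(i)-h_C(i-1)\ge H(i)$, and hence $h_C(t)\ge n(t+1)-D$.
\end{note}

\begin{para}\label{points}
We use the following facts about $\Gamma$. If $\sigma$ is the least degree of a plane curve through $\Gamma$, then $g(i)=i+1$ for $i<\sigma$, and $g$ is non-increasing from $\sigma-1$ on. We say that $g$ has a \emph{plateau of height} $t>0$ if $g(j)=g(j+1)=t$ for some $j\ge\max(2,t)$.
\begin{enumerate}[(i)]
\item At most $2i+1$ points, no $i+2$ of them collinear, impose independent conditions in degree $i$ \cite[Proposition 1]{EGH}. So if at most $m$ points of $\Gamma$ are collinear, then
\[H(i)\ge\min(n,\,2i+1,\,i+1+n-m),\qquad\text{whence}\qquad D\le n\max(n,2m)/4.\]
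If $C$ is integral and not planar, or if $C$ lies on an integral quadric, then no three points are collinear. In these cases $H(i)\ge\min(n,2i+1)$ and $D\le n^2/4$.

\item Suppose that $g$ has a plateau of height $t$ at $j$. By Davis's theorem \cite{Dav,BGM}, the greatest common divisor of $(I_\Gamma)_j$ has degree $t$. The points of $\Gamma$ on this divisor have difference function $\min(g(i),t)$, and the other points have difference function $(g(i+t)-t)_+$. This partition is invariant under monodromy, so it comes from a decomposition $C=C'\cup C''$, with $C''$ possibly empty.

\item If the ideal of the general plane section of a curve has no syzygy of degree at most $t+2$, then its elements of degree $t$ lift to the ideal of the curve \cite{St,HU}. So, for $t\le2$ in (ii), $C'$ lies on a surface of degree $t$ which contains no component of $C''$.

\item Suppose that $n\ge7$ and that $g$ has no plateau of height $1$ or $2$. Then $g(2)=3$, and $g$ decreases strictly to zero once it has fallen below $3$. Hence $H(i)\ge\min(n,3i)$, except that $H(n/3)$ may be $n-1$. Summing, and using $H(0)=1$, we get $D\le n(n+3)/6$.
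\end{enumerate}
\end{para}

\begin{lem}\label{dim1}
If $C$ has components $C_i$ of degrees $n_i$, then
\[\delta(C)\le h^0(\mo_C(1))+\sum_i(3n_i+p_a(C_i)-1).\]
In particular, $\delta(C)\le4n+\sum_{i\ge2}(n-H(i))$ when $C$ is integral.
\end{lem}

\begin{proof}
A general point of $\mb{P}^3$ lies in no embedded tangent space of $C$. It therefore defines an exact sequence
\[0\to\mo_C(1)\to N_C\to\omega_C(3)\to0\]
for the normal bundle, and similar sequences for the $C_i$. As $C$ is a general point of $\mathcal{H}_C$, its components deform with it. So the tangent space of $\mathcal{H}_C$ maps to $\bigoplus H^0(\omega_{C_i}(3))$, with kernel contained in $H^0(\mo_C(1))$. This is the first bound.

For integral $C$ the bound equals $4n+h^1(\mo_C(1))$. It remains to note that $h^1(\mo_C(i-1))-h^1(\mo_C(i))\le n-H(i)$.
\end{proof}

\begin{lem}\label{dim2}
Let $C$ be integral, let $s$ be the least degree of a surface containing it, and assume $s\ge3$. Put $R(n)=\sum_{i\ge4}(n-is+1)_+$. Then
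\[v_d(C)\ge\sum_{i=s-3}^dH(i)-4n-R(n),\qquad\text{and}\qquad R(n)\le\frac{(n-3s)_+^2}{2s}.\]
\end{lem}

\begin{proof}
Choose $P\in(I_C)_s$ very general and put $Y=\{P=0\}$. By minimality of $s$, the surface $Y$ is integral and is smooth at the general point of $C$. Let $x=0$ be the plane of $\Gamma$, and let $W\subset H^0(N_C)$ be the tangent space of $\mathcal{H}_C$.

Since $\det N_C=\omega_C(4)$, duality gives $h^0(N_C)-h^0(N_C(-4))=\chi(N_C)=4n$. So the subspace $W_1\subset W$ of sections divisible by $x^4$ has codimension at most $4n$.

The form $P$ deforms with $C$. So for $\xi\in W_1$, the section $\xi(P)$ belongs to $(S/I_C)_s$ and vanishes on the scheme $C\cap\{x^4=0\}$. Filtering by powers of $x$, we see that this scheme imposes at least $\sum_{i=s-3}^sH(i)$ conditions on $S_s$. Hence $W_2=\{\xi\in W_1:\xi(P)=0\}$ has codimension at most $h_C(s)-\sum_{i=s-3}^sH(i)$ in $W_1$.

By generic smoothness of the projection $(C,P)\mapsto P$, the elements of $W_2$ are tangent to a family of curves on $Y$ of which $C$ is a general member. Let $\tilde Y\to Y$ be a resolution and $\tilde C$ the strict transform of $C$. Then $W_2$ embeds in $H^0(\mo_{\tilde C}(\tilde C)(-4))$. Since $\mo_{\tilde Y}(1)$ is nef and big, $H^1(\mo_{\tilde Y}(-4))=0$. So $\dim W_2\le h^0(\mo_{\tilde Y}(\tilde C)(-4))$. On a general hyperplane section of $\tilde Y$, which is smooth and irreducible, $\mo_{\tilde Y}(\tilde C)(-i)$ has degree $n-is$. Restricting successively for $i\ge4$, we get $\dim W_2\le R(n)$.

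These three estimates, together with $h_C(d)-h_C(s)\ge\sum_{i=s+1}^dH(i)$, give the first claim. For the second, convexity gives
\[(n-is+1)_+\le(n-(i-\tfrac12)s)_+\le\int_{i-1}^i(n-us)_+\,du.\qedhere\]
\end{proof}

\subsection{Independent curves of least total degree}

\begin{para}\label{minimal}
For the rest of the section assume that $d\ge7$, $c<B$, $2\le k\le d-1$ and $\dim\Lambda\ge k$. If $d=7$, assume also that $c<15$.

By Theorem \ref{support}, there are integral curves $C_1,\dots,C_k$ whose classes are independent modulo $H_X$, each lying on a surface of degree at most $d/2$. Choose them with least total degree, and put $n_i=\deg C_i$. By a \emph{subcurve} we mean a union of some of the $C_i$.
\end{para}

\begin{lem}\label{blocks}
Let $C$ be a subcurve of degree $m$ on an integral surface $Y$ of degree $s\le d/2$. Then $m+n_i\le sd$ for every $C_i\subset C$. Moreover,
\[v_t(C)\ge m\bigl(t-\min(m,d/2)\bigr)-3\ \text{ if }s=1,\qquad v_t(C)\ge m\bigl(t-\min(m,d)/2\bigr)-9\ \text{ if }s=2.\]
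\end{lem}

\begin{proof}
Modulo $H_X$, the class of $C_i$ is a combination of the other components of $X\cap Y$. So one of them can replace $C_i$ without destroying independence. This component is none of the $C_j$, and by minimality it has degree at least $n_i$. This proves the first claim.

Let $p$ be the largest degree of a component of $C$, so that $m+p\le\min(2m,sd)$. On a plane, $D=\binom m2$ and $\delta(C)\le3+m(p+3)/2$. On an integral quadric, a curve of degree $n_i$ moves in a linear system of dimension at most $n_i^2/4+n_i$. So there $\delta(C)\le9+m(p/4+1)$, while $D\le m^2/4$. Now use $h_C(t)\ge m(t+1)-D$.
\end{proof}

\begin{prop}\label{single}
We have $n_i\le d$ for all $i$.
\end{prop}

\begin{proof}
Suppose that $C=C_i$ has degree $n\ge d+1$. Let $s$ be the least degree of a surface containing it, and put $\tau=n/s$ and $f=\lfloor d/2\rfloor$. Lemma \ref{blocks} gives $\tau\le d/2$, so $3\le s\le f$. We prove $v_d(C)\ge B$, which contradicts \eqref{count}.

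For $0\le a<\sigma$, the set where $g>a$ is an interval $[a,a+\lambda_a-1]$. As $C$ is integral, \ref{points}(ii) excludes plateaus of height less than $\sigma$. Hence $\lambda_a$ decreases with $a$, while $\lambda_a+2a-1$ does not decrease and has mean $n/\sigma+\sigma-2$. Either $\sigma=s$, or $\sigma<s$ and $n\le\sigma s$ by B\'ezout's theorem. In both cases this mean is at most $\tau+s-2$. Applying Chebyshev's sum inequality to $2D=\sum\lambda_a(\lambda_a+2a-1)$, and bounding $\lambda_0-1$ by the mean, we get
\begin{equation}\label{halphen}
2D\le n(\tau+s-2),\qquad H(i)=n\ \text{ for }\ i\ge\lfloor\tau+s-2\rfloor.
\end{equation}

\emph{Case 1: $2\tau\ge d+2-s$.} We have $\sum_{i\le s-4}H(i)\le\binom{s-1}{3}$ and $R(n)\le s(\tau-3)^2/2$. So Lemma \ref{dim2} and \eqref{halphen} give
\[v_d(C)\ge s\tau\Bigl(d+1-\frac s2-\tau\Bigr)-\frac{9s}{2}-\binom{s-1}{3}\ge\frac{sd(d+2-s)}{4}-\frac{9s}{2}-\binom{s-1}{3},\]
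where the second inequality uses $(d+2-s)/2\le\tau\le d/2$. The last expression is concave in $s\ge3$. It equals $B+(d^2-d-42)/4$ at $s=3$, and $B+(d^3-64d+96)/24$ at $s=d/2$. So it is at least $B$ for $d\ge8$, and also for $d=7$, where $s=3$.

\emph{Case 2: $2\tau<d+2-s$.} In the bound of Lemma \ref{dim2}, replace $n$ by $d+1$ and $H$ by $H'=\min(H,d+1)$. By \eqref{halphen}, the sum drops by at least $(n-d-1)(d+3-\tau-s)$. The subtracted terms drop by at most $(n-d-1)(4+(\tau-3)_+)$, which is no larger. Since $H'(i)\ge\min(d+1,2i+1)$, it follows that
\[v_d(C)\ge\sum_{i=s-3}^{d-4}H'(i)-R(d+1).\]
From $d+1-3s\le2(f-s)$ we get $R(d+1)\le(f-s)^2\le\sum_{i=s-3}^{f-4}H'(i)$. Hence
\[v_d(C)\ge\sum_{i=f-3}^{d-4}H'(i).\]
This is at least $d(d+1)/2-12$ for even $d$ and at least $(d+1)^2/2-16$ for odd $d$, which suffices for $d\ge9$. For $d=7$ and $d=8$, \ref{points}(iii) and (iv) bound the sum below by $1+3+6+8=18$ and $3+6+8+9=26$, while $B$ is $18$ and $25$.
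\end{proof}

\begin{lem}\label{linear}
Every subcurve $C$ of degree $n$ satisfies $v_t(C)\ge n\bigl(t-(d+5)/4\bigr)-D$. If $d=7$, then $n_i\le5$ for all $i$.
\end{lem}

\begin{proof}
Let $d=7$ and $n_i\in\{6,7\}$. Then $C_i$ is not planar. If it lies on a quadric, Lemma \ref{blocks} gives $v_7(C_i)\ge15$. Otherwise Lemma \ref{dim2}, with $s=3$, gives $v_7(C_i)\ge1+3+5+6=15$. Both contradict $c<15$.

For the first claim it suffices to show that the integer $\epsilon=\delta(C_i)-4p$, where $p=n_i$, is at most $p(d-7)/4$. We use Lemma \ref{dim1}. If $C_i$ is planar, then $2p\le d$; we have $\epsilon\le0$ for $p\le3$, and $\epsilon\le\binom{p-2}{2}\le p(2p-7)/4$ for $p\ge4$. If $C_i$ is not planar, then $\epsilon\le0$ for $p\le5$. In the remaining cases $d\ge8$. For $p=6$ we have $\epsilon\le1$. For $p\ge7$ there are two possibilities:
\begin{itemize}
\item $C_i$ lies on a quadric, and $\epsilon\le(p-6)^2/4$ as in the proof of Lemma \ref{blocks};
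\item \ref{points}(iv) applies, and $\epsilon\le D-2p+4\le(p^2-9p+24)/6$.
\end{itemize}
Either way, $\epsilon\le1$ for $p=7$, $\epsilon\le2$ for $p=8$, and $\epsilon\le p(p-7)/4$ for $9\le p\le d$.
\end{proof}

\begin{prop}\label{total}
We have $\sum n_i\le d+1$.
\end{prop}

\begin{proof}
Otherwise choose a subcurve $C$ of degree $n\ge d+2$ all of whose proper subcurves have degree at most $d+1$. By Proposition \ref{single} it has at least two components. If it has three or more, then $n\le3(d+1)/2$. So $n\le2d$ always, and $n\le12$ if $d=7$. Again we prove $v_d(C)\ge B$.

\emph{Case 1: $g$ has no plateau of height $1$ or $2$.} By \ref{points}(iv) and Lemma \ref{linear},
\[v_d(C)\ge n(9d-21-2n)/12.\]
This concave function of $n$ is at least $B=(d+2)(d-3)/2$ at $n=d+2$. The same holds at $n=2d$ when $d\ge8$, and at $n=12$ when $d=7$.

\emph{Case 2: $g$ has a plateau of height $1$ but none of height $2$.} Write $C=C'\cup C''$ as in \ref{points}(ii), with $C'$ planar of degree $m$. We use double primes for the invariants of $C''$. Since $m\le d-1$, we have $3\le d+2-m\le n''\le d+1$. So $g(2)\ge2$, and the plateau forces $m\ge5$. As there is no plateau of height $2$, the function $g''$ is at least $2$ in the interior of its support. Hence $D''\le(n'')^2/4$. By \eqref{horace} and Lemmas \ref{blocks} and \ref{linear},
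\[v_d(C)\ge md/2-3+n''(3d-9-n'')/4.\]
This is concave in $n''$. At $n''=d+2-m$ it equals $B+\bigl(6d-(d+2-m)(11-m)\bigr)/4\ge B$. At $n''=d+1$ it is at least $B+d-5/2$.

\emph{Case 3: $g$ has a plateau of height $2$.} Write $C=C'\cup C''$, where $C'$ has degree $m$, lies on a quadric and is not planar. Let $l\ge3$ be the last index with $g(l)\ge2$. Then $m\ge2l+1$, and $g''(i)=0$ for $i>l-4$. We claim that
\begin{equation}\label{quadric}
v_d(C')\ge m(d-1)/2-6+l(d-m)_+/2.
\end{equation}
For an integral quadric this follows from Lemma \ref{blocks}, as $m\ge7$. For a pair of planes, let $m_2\le m/2$ be the degree of the part of $C'$ outside the plane which contains more of it. The difference function of $C'$ has $m-l$ non-zero values, so at most $m-l$ points of its section are collinear. Thus $m_2\ge l$. Now \eqref{horace} and Lemma \ref{blocks} give
\[v_d(C')\ge md/2-m_2-6+m_2(d/2-m_2)_+,\]
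and \eqref{quadric} follows.

If $m\ge d+1$, then \eqref{quadric} already gives $v_d(C')\ge B$, contradicting \eqref{count}. Otherwise put $u=d-m\ge0$, so that $u+2\le n''\le d+1$. As $n''\ge2$, we have $l\ge5$, and so $u\le d-11$. At most $l-3<d/2$ points of $\Gamma''$ are collinear, so $D''\le n''(d+1)/4$ by \ref{points}(i). Lemma \ref{linear} gives $v_{d-2}(C'')\ge(u+2)(d-7)/2$. Adding \eqref{quadric}, we obtain $v_d(C)\ge B+d-10-u/2\ge B$.
\end{proof}

\begin{prop}\label{final}
Under the assumptions of \ref{minimal}, suppose that $d+2k\ge12$. Then $c\ge\N(k)$. If equality holds and $k\ge4$, then $C_1,\dots,C_k$ are coplanar lines.
\end{prop}

\begin{proof}
Let $C=\bigcup C_i$, which has degree $n\le d+1$. An integral curve of degree $p$ is $p$-regular \cite{GLP}, and regularity is subadditive for unions of schemes meeting in finitely many points \cite{Sid}. So $H^1(\mathcal{I}_C(d))=0$, and
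\[h_C(d)-h^0(\mo_C(1))=h^0(\mo_C(d))-h^0(\mo_C(1))\ge\sum_{i=2}^dH(i)=\N(n)+2n+\epsilon,\]
where $\epsilon=\sum_{i=2}^d\bigl(H(i)-\min(n,i+1)\bigr)$ is a sum of non-negative terms. Since $p_a(C_i)\le\binom{n_i-1}{2}$, we also have
\[\sum_i(3n_i+p_a(C_i)-1)\le2n+\sum_i\binom{n_i}{2}\le2n+\binom{n-k+1}{2}.\]
Lemma \ref{dim1} and \eqref{count} now give
\begin{equation}\label{key}
c\ge\N(k)+(n-k)(d-1-n)+\epsilon.
\end{equation}
This proves the inequality when $n\le d-1$.

Let $n\in\{d,d+1\}$. If $d-1$ points of $\Gamma$ were collinear, then $g(3)=g(4)=1$, and \ref{points}(ii), (iii) would give a planar subcurve of degree at least $d-1$. By Lemma \ref{blocks} it would consist of $d-1$ lines, forcing $k\ge d$. So \ref{points}(i) applies with $m=d-2$. For $n=d$ it gives $\epsilon\ge2d-7>d-k$. For $n=d+1$ it gives $\epsilon\ge3d-10\ge2(d+1-k)$, with strict inequality if $k\ge4$. By \eqref{key}, $c\ge\N(k)$ in both cases, strictly if $k\ge4$.

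Finally let $c=\N(k)$ and $k\ge4$. Then $n\le d-1$, $\epsilon=0$ and $n\in\{k,d-1\}$. From $\epsilon=0$ we see that $\Gamma$ is collinear, so $C$ is planar. If $n=k$, all components are lines. If $n=d-1$, the same follows from Lemma \ref{blocks}.
\end{proof}

\section{The Griffiths-Harris conjecture}

\begin{para}
It remains to treat the smallest degrees and to assemble the proof.
\end{para}

\begin{lem}\label{small}
Let $4\le d\le7$, $2\le k\le d-1$ and $(d,k)\ne(7,4)$. If $\dim\Lambda\ge k$, then $c\ge\N(k)$.
\end{lem}

\begin{proof}
For $d=4$, the space $\Lambda_{\mb{C}}$ embeds in $E_4$, so $c\ge k=\N(k)$. Let $d\ge5$ and suppose that $h(d)=c\le\N(k)-1$. Proposition \ref{pencil} gives $h(2d-5)\ge2k$. For $d=5$ this reads $c\ge2k\ge\N(k)$, a contradiction. For $d=6$ and $d=7$, counting standard monomials in Theorem \ref{egh} gives the following upper bounds.
\[\begin{array}{c|cccc|cccc}
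&\multicolumn{4}{c|}{d=6}&\multicolumn{4}{c}{d=7}\\ \hline
k&2&3&4&5&2&3&5&6\\
h(d)\le&5&8&10&11&7&11&16&17\\
h(2d-5)\le&3&5&7&8&3&5&9&10
\end{array}\]
In every column $h(2d-5)<2k$, a contradiction.
\end{proof}

\begin{thm}\label{main}
Let $3\le r\le d$ and let $L$ be an irreducible component of $\NL_{r,d}$. Then
\[\codim L\ge(r-1)(d-3)-\binom{r-3}{2}.\]
The surfaces containing $r-1$ coplanar lines form a component for which equality holds. If $d\ge8$ and $5\le r<d$, equality holds for no other component.
\end{thm}

\begin{proof}
Put $k=r-1$. For $d=3$ the bound is zero. For $d\ge4$ we have $\dim\Lambda\ge k$. Suppose that $c<\N(k)$. By Lemma \ref{small}, either $d\ge8$, or $(d,k)=(7,4)$ and $c<15$. In both cases the assumptions of \ref{minimal} hold and $d+2k\ge12$. This contradicts Proposition \ref{final}, and the inequality follows.

Unions of $k$ distinct coplanar lines form an irreducible family of dimension $2k+3$, and each imposes $\sum_{j=0}^{k-1}(d+1-j)$ conditions on $S_d$. The Fermat surface contains such a union, and a smooth surface of degree at least $3$ contains only finitely many. So the smooth surfaces containing one form an irreducible family of codimension $\N(k)$.

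On such a surface the lines $l_1,\dots,l_k$ and $H_X$ are independent. Indeed, suppose $\sum a_il_i=bH_X$. Intersecting with $H_X$ gives $\sum a_i=bd$, and intersecting with $l_j$ then gives $a_j=b$. Since $k<d$, all coefficients vanish. So the family lies in $\NL_{r,d}$, and by the inequality it is a component.

Finally, let $d\ge8$, $4\le k\le d-2$ and $c=\N(k)$. Then $c<B$, so Proposition \ref{final} shows that a very general member of $L$ contains $k$ coplanar lines. Hence $L$ is the component just described.
\end{proof}

\end{document}
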